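\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\renewcommand{\theenumi}{\alph{enumi}}
\newcommand{\on}{\operatorname}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\g}{\mathfrak g}
\newcommand{\A}{\mathcal A}
\newcommand{\D}{\mathcal D}
\newcommand{\M}{\mathcal M}
\newcommand{\bA}{\mathbf A}
\newcommand{\la}{\mathsf a}
\newcommand{\lb}{\mathsf b}
\newcommand{\RT}{\mathsf{RT}}
\newcommand{\Hom}{\on{Hom}}
\newcommand{\cs}{\on{cs}}
\newcommand{\vol}{\on{vol}}
\newcommand{\sign}{\on{sign}}
\newcommand{\WF}{\on{WF}}
\newcommand{\Op}{\on{Op}}
\newcommand{\Mas}{\on{Mas}}
\newcommand{\supp}{\on{supp}}
\newcommand{\eps}{\varepsilon}

\begin{document}
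\sloppy
\title{Witten's semiclassical formula for all compact simple Lie groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In 1989, Witten predicted that the quantum invariant of a closed 3-manifold is, at large level, a sum over flat connections weighted by Reidemeister torsion and by a phase formed from the Chern--Simons and rho invariants. We prove this formula, with its exact phase factors, for every compact connected simple Lie group, simply connected or not. On any closed oriented 3-manifold, the nondegenerate families of flat connections, reducible ones included, contribute as predicted. The remaining families contribute series in rational powers and logarithms of the level. The main tool is an atlas identifying the Verlinde space microlocally with $L^2(\R^n)$.
\end{abstract}
\maketitle

\section{Introduction}
Fix a compact, simple, simply connected Lie group $G$ and a level $k$. For a closed oriented surface $\Sigma$, the Verlinde formula equates two numbers of different origin: the dimension of a space $V_k$ constructed from the quantum group of $G$, and a Riemann--Roch number of the moduli space of flat $G$-bundles over $\Sigma$. Fuchs and Schweigert \cite{FS} conjectured formulas of this kind for the quotients $G'=G/Z$ by central subgroups. Meinrenken \cite{Me} proved their symplectic version, for at most one boundary circle, by a localization argument whose hardest step is the computation of phase factors.

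Verlinde numbers are the values on $\Sigma\times S^1$ of the Reshetikhin--Turaev invariants \cite{RT}. Witten \cite{Wi} predicted that these invariants are governed by flat bundles on every closed oriented 3-manifold $M$. With the refinements of \cite{FG,Je,Ro}, his formula reads
\begin{equation}\label{eq:witten}
\RT_k(M,G')\approx\sum_C k^{(h^1-h^0)/2}\ e^{2\pi ik\cs(C)}\ e^{\pi i\varrho(C)/4}\ \frac1{\vol G'}\int_C\sqrt\tau ,\qquad k\to\infty .
\end{equation}
The sum is over the components of $\Hom(\pi_1M,G')$, and $\cs$ is the Chern--Simons invariant. The Betti numbers $h^i$, the Atiyah--Patodi--Singer invariant $\varrho$ and the Reidemeister torsion $\tau$ are those of the flat adjoint bundle. (See Section \ref{sec:prel} for the notation.) Formula \eqref{eq:witten} is known as the \emph{semiclassical approximation conjecture}. The existence of a full expansion with these exponentials is the \emph{asymptotic expansion conjecture}; see \cite{AH,AHL}.

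The published results on the two conjectures concern special families of manifolds. They include lens spaces and torus bundles \cite{Je,HT}, mapping tori of finite order \cite{An,AH}, and, for $\on{SU}(2)$, Seifert homology spheres \cite{Ro,AHL} and Dehn fillings of the figure eight knot \cite{CM}. Charles \cite{Ch} and Andersen--Petersen \cite{AP} treated mapping tori under hypotheses on the fixed point set. They use the smooth moduli spaces of coprime rank and degree, which have no counterpart outside type $A$.

In this article we prove \eqref{eq:witten} for arbitrary $G'$ and $M$, in the following form (Theorem \ref{th:main}). Up to $O(k^{-\infty})$, the invariant is a sum of contributions from the components $C$. If $C$ is nondegenerate in the sense of Bott, which is the case for which \eqref{eq:witten} was derived, its contribution is the term in \eqref{eq:witten} times a series $1+a_1/k+\cdots$. Otherwise it is $e^{2\pi ik\cs(C)}$ times a series in rational powers of $k$ and powers of $\log k$. We do not identify the higher coefficients with Feynman integrals, and we do not exclude cancellation between different components.

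A Heegaard splitting expresses $\RT_k(M,G')$ through inner products of vectors attached to handlebodies. We show that these vectors are Lagrangian distributions, so that the inner products are finite-dimensional oscillatory integrals. This picture goes back to Witten, and has been developed in \cite{An2,Ch,CM,De,MP}. To avoid the singularities of the moduli space we add handles carrying an irreducible connection, much as in framed instanton homology \cite{KM}. We use no holomorphic model of $V_k$. Instead, unitarity and skein relations provide one \emph{chart} $L^2(\R^n)\to V_k$, in which curve operators become pseudodifferential. Germs of charts form a covering space of the smooth part of the moduli space. That part is simply connected, so the chart extends to an atlas, and we show that Dehn twists and simple currents preserve the atlas.

As in \cite{Me}, the phase factors require a separate argument. They first appear as Maslov indices. We compare these with spectral flow in an adiabatic limit, following Yoshida \cite{Yo} and Cappell--Lee--Miller \cite{CLM2}. This leaves one constant for each $G'$-bundle over $M$. For the trivial bundle it is computed by a Fresnel integral. The other bundles are reached by a rotation argument of the kind used for gluing eta invariants in \cite{Bu,BL}.

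\section{Preliminaries}\label{sec:prel}
\subsection{Notation}
We follow the Lie-theoretic conventions of \cite{Me}. Weights are real, and the kernel of $\exp$ on $\mathfrak t$ is the coroot lattice. The basic inner product, written as a dot, identifies $\g$ with $\g^*$ and defines all volumes. A level $k$ is \emph{admissible} if $k\,\zeta\cdot\zeta\in2\Z$ for all $\zeta\in\mathfrak t$ with $\exp\zeta\in Z$. These are the levels at which Chern--Simons theory for $G'$ is defined on oriented manifolds \cite{DW}. They are the multiples of a number $k_Z$, which is $1$ if $Z$ is trivial. For a level $k$ weight $\lambda$ put
\[\kappa=k+h^\vee,\qquad \hbar=\frac1{2\pi\kappa},\qquad \zeta_\lambda=\frac{\lambda+\rho}\kappa,\qquad \Delta=\exp\Big(\frac{\pi ik\dim G}{4\kappa}\Big).\]

Numbers, vectors and operators will depend on a large admissible $k$, which we usually suppress. Such a sequence is \emph{tempered} if its norm is bounded by a power of $k$. We write $\equiv$ for equality modulo $O(\hbar^\infty)$, and call a sequence \emph{classical} if it has an asymptotic expansion in nonnegative integer powers of $\hbar$. By the Weyl denominator formula, the $S$-matrix entry $S_{00}$ satisfies
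\begin{equation}\label{eq:s00}
S_{00}=\frac{\kappa^{-\dim G/2}}{\vol G}\,(1+\cdots),
\end{equation}
where the last factor is classical.

\subsection{Moduli spaces}\label{ss:moduli}
Let $\Sigma$ have genus $g\ge3$. We write $\la_i,\lb_i$ both for standard generators of $\pi_1\Sigma$ and for their holonomies. Let $X=\Hom(\pi_1\Sigma,G)/G$, and let $X^\circ$ be the open subset where the stabilizer is $Z(G)$. Denote by $\C[X]$ the coordinate ring of the $G_\C$-character scheme, with the conjugation defined by $G$. We need the following facts.
\begin{enumerate}
\item $X^\circ$ is a real analytic symplectic manifold of dimension $2n$, where $n=(g-1)\dim G$. It consists of smooth points of the character scheme, and real elements of $\C[X]$ provide local coordinates \cite{Si}. Their Hamiltonian flows on $X^\circ$ are complete, since they come from equivariant flows on $G^{2g}$ \cite{AMM}.
\item $X^\circ$ is the moduli space of regularly stable $G_\C$-bundles. It is connected and simply connected \cite[Section 3]{BMP}, and $c_1(X^\circ)=2h^\vee[\omega]\ne0$ in real cohomology \cite{KN}.
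\item Chern--Simons theory \cite{Fr} gives a prequantum $\R/\Z$-bundle $P\to X^\circ$, equivariant for the mapping class group. Parallel transport is given by the action of a cylinder. The flat connections on a handlebody $Y$ bounding $\Sigma$ form a Lagrangian submanifold, with a horizontal section $s_Y$ of $P$. For two handlebodies, $s_{Y_2}-s_{Y_1}$ is the Chern--Simons invariant on $-Y_1\cup Y_2$.
\item The same holds for $G'$ at level $k_Z$. In particular, $H^1(\Sigma,Z)\rtimes\on{Mod}(\Sigma)$ acts on the $k_Z$-th power of $P$. For $G'$-connections, $\cs$ takes values in $\R/k_Z^{-1}\Z$.
\end{enumerate}
From now on, $Y$ is the handlebody in which the $\la_i$ bound discs. Let $L=G^g/G\subset X$ be its Lagrangian, with the image $\mu$ of normalized Haar measure. Putting $\la_i=e$ in the 2-form of the fused doubles \cite{AMM} gives, for $u$ tangent to $L$ and $u'$ arbitrary,
\begin{equation}\label{eq:pair}
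\omega(u',u)=\pm\sum_i d\la_i(u')\cdot \lb_i^{-1}d\lb_i(u).
\end{equation}
The common sign of $\omega$, $P$ and $\cs$ is a matter of convention. We fix it by Proposition \ref{prop:skein}(c) and the local model in Section \ref{ss:semi}.

\subsection{Torsion and rho invariants}\label{ss:rho}
Let $M$ be a closed, connected, oriented 3-manifold, and $A\in\Hom(\pi_1M,G')$. A Heegaard splitting of genus $g_0$ presents $\pi_1M$ with $g_0$ generators and $g_0$ relators. Differentiating the relators gives an exact sequence
\begin{equation}\label{eq:fox}
0\to Z^1_A\to\g^{g_0}\xrightarrow{\ \partial\ }\g^{g_0}\to (Z^1_A)^*\to0 .
\end{equation}
Here $Z^1_A$ is the space of cocycles, of dimension $\dim G+h^1-h^0$, and the last map is Poincar\'e duality. The torsion of \eqref{eq:fox} is the square of a density $\sqrt\tau$ on $Z^1_A$; for example, $\tau=|\det\partial|^{-1}$ if $Z^1_A=0$. By means of $0\to\g/H^0\to Z^1_A\to H^1\to0$, this is the usual Reidemeister torsion. A component $C$ of $\Hom(\pi_1M,G')$ is \emph{nondegenerate} if it is a manifold with tangent spaces $Z^1_A$. Stabilizers are arbitrary, and may jump along $C$.

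For any $G'$-connection $A$, let $D_A$ be the odd signature operator of the adjoint bundle, with eta invariant $\eta(A)$. Put $\varrho(A)=\eta(A)-\eta_0$, where $\eta_0$ belongs to the trivial connection. We use two consequences of \cite{APS}.
\begin{enumerate}
\item For one of the two sign conventions for $D_A$, which we adopt, $\varrho-8h^\vee\cs$ changes along a path of connections and metrics by twice the spectral flow. Here $\cs$ is continued as a real number, and zero eigenvalues at the end points count one half.
\item On flat connections, $\varrho$ is independent of the metric, is additive under connected sums, and vanishes for $S^1\times S^2$.
\end{enumerate}

\subsection{Quantum invariants}
The quantum group of $G$ at level $k$ defines a unitary modular category \cite{BK,Ki,We}, and hence a unitary topological field theory \cite{Tu}, normalized by $\RT_k(S^3)=S_{00}$. Let $V_k$ be the Hilbert space of $\Sigma$; inner products are antilinear in the first argument. Colored ribbon graphs in $\Sigma\times[0,1]$ act on $V_k$.

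An oriented simple closed curve $\gamma$ splits $V_k$ into orthogonal summands, labeled by the level $k$ weights $\lambda$. Coloring $\gamma$ by a linear combination $f$ of characters gives an operator $f(\gamma)$. On the summand $\lambda$, this operator and the Dehn twist act by
\begin{equation}\label{eq:twist}
f(\gamma)=f(\exp\zeta_\lambda),\qquad \theta_\gamma=\exp\big(i(|\zeta_\lambda|^2-|\zeta_0|^2)/2\hbar\big).
\end{equation}

Each $c\in Z$ determines an invertible object, its \emph{simple current}. At admissible levels these objects have trivial twists and trivial double braidings with each other. Passing one of them through a strand of color $\lambda$ produces the factor $c^{\pm\lambda}$. Let $J_{\gamma,c}$ be the unitary operator given by $\gamma$ with this color. If $\gamma'$ crosses $\gamma$ once and is suitably oriented, then
\begin{equation}\label{eq:comm}
J_{\gamma,c}=J_{\gamma',c}\,\theta_\gamma\,J_{\gamma',c}^{-1}\,\theta_\gamma^{-1},
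\end{equation}
since both sides act on the summand $\lambda$ by that factor.

By the surgery formula, the invariant $\RT_k(M;z)$ of $M$ with a link of simple currents depends only on the class $z\in H_1(M,Z)$ of the link. The invariant for $G'$ is the sum over bundles
\[\RT_k(M,G')=\frac{\#Z}{\#H_1(M,Z)}\sum_{z\in H_1(M,Z)}\RT_k(M;z).\]
It is the invariant of the modularization \cite{Br} of the subcategory given by the weights of $G'$.

Let $\Sigma_0\subset S^3$ be the standard Heegaard surface of genus $g_0\geq 1$. Let $v_0,v_0'$ be the unit vectors of the lower and upper handlebodies, in which the $\la_i$, respectively the $\lb_i$, bound discs, with $\langle v_0',v_0\rangle=S_{00}^{g_0}$. The vector $v_0'$ is obtained from $v_0$ by a word in the twists and $\Delta$ that is independent of $k$. Every $M$ arises by regluing with a product of twists about nonseparating curves $\gamma_1,\ldots,\gamma_r$, with exponents $e_j=\pm1$. Equivalently, it arises by surgery on these curves, placed on parallel copies of $\Sigma_0$, with framings $-e_j$ relative to the surface. If $Q$ is the linking matrix, the surgery formula becomes
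\begin{equation}\label{eq:heegaard}
\RT_k(M,G')=(\#Z\ S_{00})^{1-g_0}\sum_{c\in Z^{g_0}}\langle v_0',\,J_c\,U_M\,v_0\rangle,
\end{equation}
where
\[U_M=\Delta^{-\sign Q-\sum e_j}\,\theta_{\gamma_1}^{e_1}\cdots\theta_{\gamma_r}^{e_r},\qquad J_c=\prod_iJ_{\la_i,c_i}.\]
Here we used that the $\la_i$ generate $H_1(M,\Z)$.

\subsection{The skein algebra}
Let $\A$ be the skein algebra of $\Sigma$ over the ring $\C\{\hbar\}$ of convergent power series. It is spanned by ribbon graphs in $\Sigma\times[0,1]$, colored by Weyl modules of the quantum group and their intertwiners, modulo local relations. The product $aa'$ places $a$ above $a'$. An element involves finitely many colors and coupons, so it acts on $V_k$ for all large $k$. Let $v\in V_k$ be the unit vector of $Y$.

\begin{proposition}\label{prop:skein}\leavevmode
\begin{enumerate}
\item $\A$ has an involution which specializes to the adjoint. Every $a\in\A$ has operator norm $O(1)$.
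\item There is a $\C\{\hbar\}$-linear map $\sigma=\sigma_0+\hbar\sigma_1\colon\A\to\C[X][\hbar]/\hbar^2$ with $\sigma(a^*)=\overline{\sigma(a)}$, inducing $\A/\hbar\A\cong\C[X]$. For simple closed curves, $\sigma_1(f(\gamma))=0$.
\item $\sigma(aa')=\sigma(a)\sigma(a')+\frac\hbar{2i}\{\sigma(a),\sigma(a')\}$. Moreover $i[a,a']=\hbar a''$ for an element $a''$ with $\sigma(a'')=\{\sigma(a),\sigma(a')\}$.
\item Conjugation by $\theta_\gamma$ or $J_{\gamma,c}$ is induced by a $*$-automorphism of $\A$. It acts on symbols by the Dehn twist, respectively by the class in $H^1(\Sigma,Z)$ dual to $(\gamma,c)$.
\item $\langle v,av\rangle\to\int_L\sigma_0(a)\,\mu$. If $\sigma_0(a)$ vanishes on $L$, then $av\in\hbar\A v$.
\end{enumerate}
\end{proposition}
\begin{proof}
(a) The inner product on a tensor product of Weyl modules is the product of the contravariant forms, twisted by the unitarized $R$-matrix $\bar R$ \cite{Ki,We}. It is analytic in $\hbar$, and so are adjoints of coupons. The involution reflects $[0,1]$ and takes these adjoints. In bridge position, a graph is the composition of a coupon $f\colon\mathbf 1\to W$, a surface braid, and a coupon with target $\mathbf 1$. The braid acts unitarily. The first coupon has norm $(f^*f)^{1/2}$ with $f^*f\in\C\{\hbar\}$, and similarly for the second.

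(b) Let $\mathsf t=\sum e_\alpha\otimes e_\alpha$ for an orthonormal basis of $\g$. Modulo $\hbar^2$, twisting by $\bar R^{1/2}$ identifies our category, with its adjoints, with that of unitary $G$-modules, the braiding being the flip times $1+\frac\hbar{2i}\mathsf t$. Define $\sigma$ on a diagram by parallel transport along the edges, inserting $1\pm\frac\hbar{2i}\mathsf t$ at crossings of sign $\pm$.

Now set $\hbar=0$. Pushing graphs onto the bouquet of generators identifies $\A/\hbar\A$, by the Peter--Weyl theorem, with a quotient of $\C[G^{2g}]^G$. The relations come from sliding an edge across the 2-cell. They span the invariant part of the ideal of $\prod[\la_i,\lb_i]=e$, so the quotient is $\C[X]$.

(c) Let $\mathsf t_1,\ldots,\mathsf t_l$ be the signed insertions of $\mathsf t$ at the intersections of $a$ with $a'$. Their sum is the Poisson bracket \cite{Go,AMR}, which gives the first formula. The double braiding acts on each isotypic component by exactly $\exp(\hbar\mathsf t/i)$. Hence the difference of the two crossings at the $j$-th point is $\hbar/i$ times a coupon which equals $\mathsf t_j$ modulo $\hbar^2$. Changing the crossings one at a time, we obtain an element $a''$ whose symbol is given by inserting
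\[\sum_j\mathsf t_j\Big(1+\frac\hbar{2i}\sum_{j'<j}\mathsf t_{j'}-\frac\hbar{2i}\sum_{j'>j}\mathsf t_{j'}\Big)=\sum_j\mathsf t_j .\]

(d) For $\theta_\gamma$ this is naturality. Conjugation by $J_{\gamma,c}$ multiplies a graph by $c^{\pm\lambda}$ for each strand of color $\lambda$ crossing $\gamma$.

(e) The skein module of $Y$ is generated over $\A$ by the empty graph. It is free on spin networks with one edge through each handle, and reduces modulo $\hbar$ to $\C[G^g]^G$. This gives the second claim. A network with a nontrivial color on such an edge is orthogonal to $v$ and has Haar integral zero, which gives the first.
\end{proof}

By a \emph{Hamiltonian} we mean a self-adjoint $H\in\A$ with $\sigma_1(H)=0$. By (b), every real element of $\C[X]$ is the symbol of a Hamiltonian.

\subsection{Lagrangian distributions}\label{ss:semi}
For this material see \cite{Du,GS,Zw}, and \cite{CLM1} for the Maslov index. We use Weyl quantization $\Op$ on $\R^n$, with classical symbols $b\sim b_0+\hbar b_1+\cdots$, and call $b_1$ the subprincipal symbol. An identity between operators with domain $L^2(\R^n)$ holds \emph{on} an open set $B\subset T^*\R^n$ if it holds after composing on the right with $\Op(b)$, for all $b\in C_c^\infty(B)$. For operators from $L^2(\R^n)$ to itself we insert such cutoffs on both sides.

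Give $T^*\R^n\times\R/\Z$ the connection $ds-p\,dq$. Let $\Lambda\subset T^*\R^n$ be Lagrangian, with a horizontal section $s$ and a positive density $\mu$. A Lagrangian distribution for $(\Lambda,s)$ is locally of the form
\[(2\pi\hbar)^{-d/2}\int_{\R^d}e^{i\phi(q,\vartheta)/\hbar}\,b(q,\vartheta;\hbar)\,d\vartheta,\]
where $b$ is classical and $\phi$ is a nondegenerate phase function for $\Lambda$ with critical value $s$. Only $s$ modulo $\Z$ matters, because $\kappa\in\Z$. We call the distribution \emph{special} if its principal symbol is $\sqrt\mu$ times an eighth root of unity. Likewise, consider a microlocally unitary Fourier integral operator, attached to a canonical transformation with a connection-preserving lift. We call it \emph{special} if its symbol is the Liouville half-density times an eighth root of unity.
\begin{enumerate}
\item Special operators exist locally for every lifted canonical transformation, and are closed under products and adjoints. They take special distributions to special distributions, transporting $(\Lambda,s,\mu)$.
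\item Let $F$ be a self-adjoint pseudodifferential operator with zero subprincipal symbol. Then $e^{-itF/\hbar}$ is special, for the Kostant lift of the Hamiltonian flow. If $Fu\equiv0$ for a Lagrangian distribution $u$, the principal symbol of $u$ is invariant under the flow.
\item The root of unity of a special distribution at $z\in\Lambda$ is intrinsically an element of a $\Z_8$-torsor depending only on $T_z\Lambda$. These torsors form the \emph{Maslov covering} $\M$ of the bundle of Lagrangian planes, on which special operators act. Two elements of $\M$ over the same point $z$ have an invariant pairing $\eps$. For distributions $\eps_je^{iS_j/\hbar}b_j$ with $b_j$ positive to leading order, it is
\[\eps=\bar\eps_1\eps_2\exp\big(\tfrac{\pi i}4\sign(S_2-S_1)''\big).\]
Along a path of pairs, $\eps$ is multiplied by $\exp(-\frac{\pi i}2\Mas)$, where $\Mas$ is the Maslov index with end points counted one half. This is the usual sign of $\Mas$: in a symplectic manifold, attaching a sphere to a strip between two Lagrangians adds $\int\omega$ to the action and $2\int c_1$ to $\Mas$.
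\end{enumerate}

\section{An atlas for the Verlinde space}
\subsection{Functions of skein operators}
For a tuple $y=(y_1,\ldots,y_l)$ of uniformly bounded self-adjoint operators, put
\[f(y)=(2\pi)^{-l}\int\hat f(s)\,e^{is\cdot y}\,ds .\]
This is the Weyl functional calculus \cite{And}. It depends only on the restriction of $f$ to a fixed ball, so it is defined for all smooth $f$, and $\|f(y)\|$ is bounded by a constant times the $C^{l+1}$-norm of $f$ on that ball. Polynomials go to symmetrized products. For commuting operators it is the usual functional calculus.

Fix self-adjoint elements $x=(x_1,\ldots,x_N)$ generating $\A$ modulo $\hbar$. Their symbols embed $X$ in $\R^N$, whose coordinates we denote by $\xi_j$. The following is proved in Appendix \ref{app:a}.

\begin{proposition}\label{prop:calc}\leavevmode
\begin{enumerate}
\item Let $y$ be a tuple of self-adjoint elements of $\A$, equal to $\mathsf y(x)$ modulo $\hbar$ for a real polynomial map $\mathsf y$. Then $f(y)f'(x)\sim\sum\hbar^jf_j(x)$, where $f_0=(f\circ\mathsf y)f'$. Each $f_j$ is a finite sum of terms $(\partial^\alpha f\circ\mathsf y)\,\partial^{\alpha'}f'$ with polynomial coefficients.
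\item For self-adjoint $H\in\A$ there is a flow $\varphi_t$ on $\R^N$, extending the Hamiltonian flow on $X^\circ$, such that $e^{itH/\hbar}f(x)e^{-itH/\hbar}\sim\sum\hbar^jf_{j,t}(x)$. The coefficients are smooth in $t$, and $f_{0,t}=f\circ\varphi_t$.
\end{enumerate}
The remainders, and any given derivative of a coefficient, are bounded in terms of finitely many derivatives of $f$ and $f'$, locally uniformly in $t$.
\end{proposition}

Thus the operators with an expansion $F\sim\sum\hbar^jf_j(x)$ form an algebra $\Psi$, which contains the operators from $\A$. For a tempered vector $w$, let $\WF(w)\subset\R^N$ be the set of common zeros of the leading terms $f_0$ of all expansions with $Fw\equiv0$. It is compact.

If $\supp f$ misses $\WF(w)$, then $f(x)w\equiv0$. Indeed, by a partition of unity we may assume that some such $f_0$ has no zeros on $\supp f$. Then $f(x)-(f/f_0)(x)F$ is $\hbar$ times an expansion supported in $\supp f$, and we iterate.

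Every polynomial relation among the $\sigma_0(x_j)$ is a leading term of the zero operator. Hence $\WF(w)$ consists of real points of the character scheme. By Propositions \ref{prop:skein}(d) and \ref{prop:calc}, the operators $e^{-itH/\hbar}$, $\theta_\gamma$ and $J_{\gamma,c}$ normalize $\Psi$, and they move wave front sets by the corresponding transformations.

\subsection{Charts}
\begin{definition}
A \emph{chart} consists of a symplectic embedding $\psi\colon B\to X^\circ$ of an open set $B\subset T^*\R^n$, a connection-preserving lift $\hat\psi\colon B\times\R/\Z\to P$, and a tempered operator $T\colon L^2(\R^n)\to V_k$, such that on $B$
\[T^*T\equiv1,\qquad aT\equiv T\tilde a\quad(a\in\A).\]
Here $\tilde a$ is required to be pseudodifferential, with symbol $\sigma(a)\circ\psi+O(\hbar^2)$. Two charts are \emph{compatible at} $m$ if $T'\equiv TW$ near $\psi'^{-1}(m)$, for a special operator $W$ attached to $\hat\psi^{-1}\hat\psi'$.
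\end{definition}

Since $\tilde a\equiv T^*aT$, the map $a\mapsto\tilde a$ is a $*$-homomorphism to symbols on $B$. Duhamel's formula gives $e^{is\cdot y}T\equiv Te^{is\cdot\tilde y}$, with errors growing polynomially in $s$, and hence $f(y)T\equiv Tf(\tilde y)$. The operator $f(\tilde y)$ is pseudodifferential, with zero subprincipal symbol if the $y_j$ are Hamiltonians. So every $F\in\Psi$ has a local model $\tilde F$. If $F$ is self-adjoint, Duhamel's formula and Egorov's theorem on $\R^n$ show that
\begin{equation}\label{eq:duhamel}
e^{-itF/\hbar}\,T\equiv T\,e^{-it\tilde F/\hbar}
\end{equation}
near any point whose trajectory stays in $B$ up to time $t$.

Suppose $T$ has all the properties of a chart, except possibly for the condition on subprincipal symbols. Its \emph{defect} is
\[\delta(a)=\tilde a_1-\sigma_1(a)\circ\psi .\]
It vanishes on $\hbar\A$. Comparing Proposition \ref{prop:skein}(c) with the Weyl product, we see that $\delta$ is a derivation of $\C[X]$, both for the product and for the Poisson bracket. It is therefore a real symplectic vector field on $B$.

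\begin{lemma}\label{lem:flow}
Let $H$ be a Hamiltonian, with lifted flow $\hat\varphi_t$, and let $(T,\hat\psi)$ be a chart. Then $(e^{-itH/\hbar}T,\hat\varphi_t\hat\psi)$ is a chart for all $t$. It is compatible with $(T,\hat\psi)$ at $\varphi_t(m)$ if the trajectory of $m$ stays in $\psi(B)$ up to time $t$.
\end{lemma}
\begin{proof}
By Proposition \ref{prop:calc}(b), $e^{-itH/\hbar}T$ intertwines $a$ with an operator $\tilde a_t$ of principal symbol $\sigma_0(a)\circ\varphi_t\circ\psi$. Write $i[H,a]=\hbar a''$ as in Proposition \ref{prop:skein}(c). Then $\partial_t\tilde a_t=\widetilde{a''}_t$ and $\sigma_1(a'')=\{\sigma_0(H),\sigma_1(a)\}$. So the defects satisfy $\partial_t\delta_t(a)=\delta_t(a'')$. As $\delta_t$ is a derivation, this is a homogeneous linear system of ordinary differential equations for the functions $\delta_t(x_j)$. They vanish at $t=0$, and hence for all $t$. The last claim follows from \eqref{eq:duhamel}.
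\end{proof}

Compatibility at $m$ is an equivalence relation, and it is an open condition on $m$. The pairs consisting of a point and a class of charts therefore form an \'etale space $E\to X^\circ$.

\begin{proposition}\label{prop:cover}
Every connected component of $E$ maps homeomorphically onto $X^\circ$.
\end{proposition}
\begin{proof}
By Lemma \ref{lem:flow}, each Hamiltonian flow lifts to a continuous action of $\R$ on $E$. Given $m$, choose $2n$ Hamiltonians whose vector fields form a basis at $m$, and let $\varphi_t$, $t\in\R^{2n}$, be the composition of their flows. For $t$ in a small cube, $\varphi_t(m)$ parametrizes a neighborhood of $m$. Since each $\varphi_t$ acts bijectively on $E$, the preimage of this neighborhood is the disjoint union of the continuous sections $t\mapsto\varphi_t(e)$, with $e$ in the fiber over $m$. So $E$ is a covering of the simply connected space $X^\circ$.
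\end{proof}

We call a component of $E$ an \emph{atlas}. Hamiltonian flows preserve each atlas, and so does multiplication by $\Delta$. We will see in Proposition \ref{prop:first} that $E$ is not empty.

\subsection{Dehn twists and simple currents}
By Proposition \ref{prop:skein}(d), the operator $\theta_\gamma$ acts on $E$, using the natural lift of the Dehn twist to $P$. So does $J_{\gamma,c}$, using any connection-preserving lift of its action on $X^\circ$. Such lifts exist because $X^\circ$ is simply connected, and they are unique up to a constant. For nonseparating $\gamma$ we choose the lift given by the commutator \eqref{eq:comm}. Constants cancel in a commutator, so this choice induces the natural action of \ref{ss:moduli}(d) on the $k_Z$-th power of $P$.

\begin{proposition}\label{prop:dehn}
For nonseparating $\gamma$, the operators $\theta_\gamma$ and $J_{\gamma,c}$ preserve each atlas.
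\end{proposition}
\begin{proof}
Choose $m\in X^\circ$ with trivial holonomy around $\gamma$. Let $y$ be the commuting Hamiltonians $f(\gamma)$, where $f$ runs through the real and imaginary parts of the fundamental characters. Near $e$, the analytic class function $\exp\zeta\mapsto|\zeta|^2/2$ is a smooth function $h$ of these $f$. By \eqref{eq:twist},
\[\theta_\gamma\, b(y)=e^{-i|\zeta_0|^2/2\hbar}\,e^{ih(y)/\hbar}\,b(y)\]
for a cutoff $b$ equal to $1$ near the value corresponding to $e$. The scalar factor is classical, with leading term $1$. The point $m$ is stationary for the flow of $h(y)$. Hence \eqref{eq:duhamel} shows, for any chart around $m$, that $\theta_\gamma T\equiv TW$ near $\psi^{-1}(m)$, with $W$ special for the lifted flow at time $-1$.

By the intertwining relations, this lifted flow and the lifted Dehn twist cover the same map near $m$. Both preserve the connection. Both are the identity on the fiber over $m$: the first because $|\zeta|^2/2$ vanishes to second order there, the second because the twist fixes a connection vanishing near $\gamma$. So they agree near $m$. Thus $\theta_\gamma$ fixes every point of $E$ over $m$, and it preserves every component. The same is then true of the commutator \eqref{eq:comm}.
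\end{proof}

\section{The vector of a handlebody}
\subsection{Adding handles}
From now on $\Sigma=\Sigma_0\#\Sigma_1$, where $\Sigma_1$ has genus $g_1=2\dim G$. Choose $\dim G$ regular elements of $G$ whose Cartan subalgebras span $\g$, and list each of them twice. The resulting point of $G^{g_1}$ has stabilizer $Z(G)$. Let $\D$ be a small ball through it, transverse to the orbit, on which any $g_1-1$ of the Cartan subalgebras still span $\g$. Then
\[L^\circ=G^{g_0}\times\D\]
is a connected open subset of $L\cap X^\circ$. On it, $\mu$ is the product of normalized Haar measure with a density on $\D$.

\begin{lemma}\label{lem:kill}
There are Hamiltonians $H$ with $Hv=0$, whose symbols vanish on $L$, and whose vector fields preserve $\mu$ and span $TL^\circ$.
\end{lemma}
\begin{proof}
Let $i>g_0$ and $j\ne i$. A neighborhood of $\lb_i\cup\la_j$ is a pair of pants, with third boundary curve $\gamma=\lb_i\la_j^{\pm1}$. The framed curves $\gamma$ and $\lb_i$ are isotopic in $Y$. So for real $f$, the Hamiltonian $H=f(\gamma)-f(\lb_i)$ annihilates $v$. By \eqref{eq:pair}, its flow on $L$ is $\lb_j\mapsto\lb_j\exp(\pm t\nabla f(\lb_i))$. The gradients $\nabla f(\lb_i)$ span the Cartan subalgebra of $\lb_i$, and the claim follows from the choice of $\D$.
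\end{proof}

Let $y$ be self-adjoint skein elements supported in the summand $\Sigma_1$, whose symbols generate the invariant polynomials in the $\lb_i$ with $i>g_0$. Take a bump function supported close to the value of $y$ at the center of $\D$. We write $\chi$ both for this function and for the operator $\chi(y)$.

\begin{lemma}\label{lem:cut}
$\WF(\chi v)\subset L^\circ$, and $\|\chi v\|^2\to\int\chi^2\mu>0$.
\end{lemma}
\begin{proof}
The limit follows from Proposition \ref{prop:skein}(e) by polynomial approximation. By the same proposition, a point of $\WF(\chi v)$ is a real point of $G_\C^g/\!/G_\C$, whose image in $G_\C^{g_1}/\!/G_\C$ is close to the center of $\D$. The latter quotient is smooth there, and its fibers are single orbits. For dimension reasons, $\D$ is open in its real locus. We may therefore represent the point by a tuple whose last $g_1$ entries lie in $\D$. Such a tuple is stable, so it is conjugate to its image under the conjugation fixing $G$. The conjugating element centralizes the last $g_1$ entries, and hence is central. Thus the tuple lies in $G^{g_0}\times\D$.
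\end{proof}

\subsection{Construction of a chart}
\begin{proposition}\label{prop:first}
Let $m\in L^\circ$. There are a chart around $m$, a special distribution $u$ for the pullback of $(L,s_Y,\mu)$, and scalars $\nu$ with $|\nu|\to1$, such that $m\notin\WF(v-\nu Tu)$.
\end{proposition}
Here and below, distributions are cut off to have compact microsupport in the domain of the chart.
\begin{proof}
\emph{Step 1: coordinates.} Order the generators so that $\xi_1,\ldots,\xi_n$ are coordinates on $L$ near $m$. For $t\in\R^n$ put
\[U(t)=e^{-it_nx_n/\hbar}\cdots e^{-it_1x_1/\hbar},\]
and let $\varphi_t$ be the corresponding composition of flows. Then
\begin{equation}\label{eq:shift}
U(t+\hbar s)=U(t)\,e^{-is_nx_n(t)}\cdots e^{-is_1x_1(t)},
\end{equation}
where $x_j(t)$ is the conjugate of $x_j$ by the factors to its right. Let $p_j(t,\xi)$ be the leading term of $x_j(t)$, so that $p_j(0,\xi)=\xi_j$. The maps
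\[(t,\xi)\mapsto(t,p(t,\xi))\in T^*\R^n,\qquad (t,\xi)\mapsto\varphi_t(\xi)\in X^\circ\]
are local diffeomorphisms on $\R^n\times L$ near $(0,m)$. For the second map this holds because $L$ is Lagrangian. We use the first map as an identification, and call the second one $\psi$.

\emph{Step 2: the operator.} For $f\in C_c^\infty(\R^n\times\R^N)$ supported near $(0,m)$, define
\[T_fu=\int u(t)\,U(t)f(t,x)v\,dt,\qquad [f]=\supp f\cap(\R^n\times L).\]
Each of the following operators has an expansion $\sum\hbar^jT_{f_j}$ with $[f_j]\subset[f]$, valid uniformly in $t$ for the integral kernels.

(i) The operator $aT_f$, for $a\in\A$. Here $f_0=(\sigma_0(a)\circ\psi)f$ on $\R^n\times L$. This follows by applying Proposition \ref{prop:calc} to $U(t)^{-1}aU(t)f(t,x)$.

(ii) The operator $T_fF$, where $F$ is the right quantization of a compactly supported symbol $b(t,p)$. Here $f_0=b(t,p(t,\xi))f$, and also $[f_j]\subset\supp b$. Indeed, with $\check b$ the inverse Fourier transform in $p$, the kernel is
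\[\int\check b(t,s)\,U(t+\hbar s)f(t+\hbar s,x)v\,ds .\]
Insert \eqref{eq:shift}, and expand by Taylor's formula and Proposition \ref{prop:calc}. The coefficients are $e^{-is\cdot p(t,\xi)}$ times polynomials in $s$, and the remainders grow polynomially in $s$. So we may integrate term by term.

(iii) The operator $T_f$ itself, if $f$ vanishes on $\R^n\times L$. Here $f_0=0$. Indeed, $m$ is a smooth point of $G_\C^g/\!/G_\C$, so $L$ is cut out transversally near $m$ by real polynomials $\ell_j$ vanishing on all of $L$. Write $f=\sum f^{(j)}\ell_j$ with $[f^{(j)}]\subset[f]$. Then apply Proposition \ref{prop:calc}(a), and use $\ell_j(x)v\in\hbar\A v$.

Now put $T=T_f$, for a fixed $f$ equal to $1$ near $(0,m)$. Let $B$ be a small ball in $\R^n\times L$ around $(0,m)$ on which $f=1$. Suppose $[f']\subset B$. Choosing $b=f'$ on $B$, rules (ii) and (iii) show that $T_{f'}-TF$ is $\hbar$ times an expansion whose coefficients satisfy $[f_j]\subset[f']$. By induction and Borel summation,
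\begin{equation}\label{eq:divide}
T_{f'}\equiv TF
\end{equation}
for a pseudodifferential operator $F$ with principal symbol $f'|_B$. Apply this to the expansion of $aT\Op(b)$, where $b\in C_c^\infty(B)$ equals $1$ near the center. After shrinking $B$, we obtain $aT\equiv T\tilde a$ on $B$, where $\tilde a$ has principal symbol $\sigma_0(a)\circ\psi$.

Next take for $f'$ a bump function at $(0,m)$, and evaluate the kernels in \eqref{eq:divide} at $t=0$. This gives
\begin{equation}\label{eq:vac}
f'(0,x)v\equiv T(F\delta_0).
\end{equation}
Up to a power of $\hbar$, the function $F\delta_0$ is a Lagrangian distribution for $\{t=0\}=\psi^{-1}(L)$, with nonzero principal symbol at $m$.

\emph{Step 3: normalization.} The operator $K=T^*T$ satisfies $\tilde x_j^*K\equiv K\tilde x_j$. By Lemma \ref{lem:schur}, after shrinking $B$, we have $K\equiv\nu_0F_0$ with $\nu_0$ a tempered real scalar and $F_0$ pseudodifferential and positive. The norm of \eqref{eq:vac} has a positive limit, so $\nu_0>0$ and $1/\nu_0$ is tempered. Replacing $T$ by $\nu_0^{-1/2}TF_0^{-1/2}$, we achieve $T^*T\equiv1$. Then $a\mapsto\tilde a$ is a $*$-homomorphism, and in particular $\psi$ is symplectic. The defect is the Hamiltonian vector field of a real function $b$ on the ball $B$. Replacing $T$ by $Te^{i\Op(b)}$ removes it.

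Choose $\hat\psi$ so that it takes the zero section over $\{t=0\}$ to $s_Y$. We now have a chart. By \eqref{eq:vac}, $m\notin\WF(v-\nu Tu)$, where $u$ is a Lagrangian distribution with nonzero principal symbol and $\nu^{\pm1}$ are tempered. The Hamiltonians of Lemma \ref{lem:kill} satisfy $\tilde Hu\equiv0$ near $m$. By \ref{ss:semi}(b), the principal symbol of $u$ is a constant times $\sqrt\mu$, and we absorb the constant in $\nu$. Proposition \ref{prop:skein}(e) then gives $|\nu|\to1$.
\end{proof}

\subsection{Inner products}
Fix the atlas containing this chart. Its transition operators glue the local Maslov coverings to a covering $\M$ of the bundle of Lagrangian planes in $TX^\circ$.

A \emph{handlebody state} is a vector $w=Uv$, given by a word $U$ in $\Delta$, $\theta_\gamma$, $J_{\gamma,c}$ and their inverses, with $\gamma$ nonseparating curves in the summand $\Sigma_0$. The word carries $(L^\circ,s_Y,\mu)$ to data $(L_w,s_w,\mu_w)$. The points of $L_w$ are flat connections on a $G'$-bundle over a handlebody $Y_w$, trivialized over $\partial Y_w=\Sigma$.

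\begin{proposition}\label{prop:state}
For every $m\in L_w$ there are a chart of the atlas and a special distribution $u$ for the pullback of $(L_w,s_w,\mu_w)$, such that $m\notin\WF(w-\nu Tu)$. The scalars $\nu$ do not depend on $w$ or $m$. Furthermore, $\WF(\chi w)\subset L_w$.
\end{proposition}
\begin{proof}
For $w=v$ the first claim holds at one point. The flows of Lemma \ref{lem:kill} fix $v$ and preserve the atlas. They preserve $\mu$, and they preserve $s_Y$ because their Hamiltonians vanish on $L$. Any two points of $L^\circ$ are joined by a chain of their trajectories, so the claim holds on all of $L^\circ$. For general $w$, apply Proposition \ref{prop: dehn}. The last claim follows from Lemma \ref{lem:cut}, since $U$ commutes with $\chi$.
\end{proof}

In particular, $w$ determines a continuous lift of the tangent planes of $L_w$ to $\M$. For two states, the pairing $\eps$ is thus defined at every point of $L_w\cap L_{w'}$.

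\begin{proposition}\label{prop:inner}
Modulo $O(\hbar^\infty)$, the ratio $\langle\chi w,\chi w'\rangle/\|\chi v\|^2$ is a finite sum of integrals
\begin{equation}\label{eq:osc}
\int_{\R^n}e^{2\pi i\kappa S(q)}\,b(q;\hbar)\,dq .
\end{equation}
Each is written in real analytic Darboux coordinates around a point of $L_w\cap L_{w'}$, in which $L_w$ is the zero section and $L_{w'}$ is the graph of $dS$. The function $S$ is real analytic, and $b$ is classical, with support as small as we please. At the critical points,
\[S=s_{w'}-s_w,\qquad e^{\pi i\sign S''/4}\,b_0\,dq=\eps\ \frac{f\chi^2\sqrt{\mu_w\mu_{w'}}}{\int\chi^2\mu},\]
where $f$ runs through a partition of unity.
\end{proposition}
\begin{proof}
Insert a fine partition of unity $1=\sum f(x)$ into the inner product. Only terms supported near both wave front sets contribute. By Proposition \ref{prop:state}, such a term equals $|\nu|^2\langle u,Fu'\rangle$, where $F$ has principal symbol $f\chi^2$. Both Lagrangians are analytic, so analytic Darboux coordinates of the stated kind exist. A special operator transforms the term to these coordinates, where it becomes $|\nu|^2$ times \eqref{eq:osc}. For $w=w'=v$, the same argument shows that $\|\chi v\|^2/|\nu|^2$ is classical, with leading term $\int\chi^2\mu$. Hence $\nu$ cancels in the ratio.
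\end{proof}

The summand of $V_k$ with color $0$ on the separating curve is the tensor product of the spaces for $\Sigma_0$ and $\Sigma_1$. It contains $v=v_0\otimes v_1$, as well as the handlebody state $v'=v_0'\otimes v_1$. Words $U$ act on the first factor and $\chi$ acts on the second. Therefore
\begin{equation}\label{eq:factor}
\langle v_0',Uv_0\rangle=\langle\chi v',\chi Uv\rangle/\|\chi v\|^2 .
\end{equation}

\section{Phase factors}
In this section we express the roots of unity $\eps$ in terms of rho invariants.

\subsection{Comparison with spectral flow}
Fix a metric on $\Sigma$, and on each handlebody a metric which is a product near the boundary. By a \emph{path} for the pair $(w,w')$ we mean a smooth family $\bA=(A_s)_{0\le s\le1}$ of flat connections on $\Sigma$, constant near the ends, whose classes run in $X^\circ$ from $L_w$ to $L_{w'}$. Any two paths are homotopic, since $X^\circ$ is simply connected, while the two Lagrangians and the gauge group are connected.

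The harmonic 1-forms for $A_s$ form a bundle over $[0,1]$, the pullback of $TX^\circ$. It has a complex structure $\mathsf I$, and a unitary connection $\nabla$ defined by orthogonal projection. Let $\ell,\ell'$ be the tangent planes of $L_w,L_{w'}$ at the ends. Transport $s_w$ in $P$, and the lift of $\ell$ to $\M$ by means of $\nabla$. Comparison at the other end gives an action $S(\bA)\in\R/\Z$ and a root of unity $\eps(\bA)$. For constant paths, these are the quantities of Proposition \ref{prop:inner}.

For $R>0$, the path defines a $G'$-connection $\bA^R$ on
\[-Y_w\ \cup\ [0,R]\times\Sigma\ \cup\ Y_{w'},\]
flat on the handlebodies and equal to $A_{r/R}$ on $\{r\}\times\Sigma$. By \ref{ss:moduli}(c),(d) and our choice of lifts, $\cs(\bA^R)=S(\bA)$ modulo $k_Z^{-1}\Z$. Let $d_\bA$ be the operator $\mathsf I\nabla_s$ on $[0,1]$, with boundary conditions $\ell,\ell'$. In Appendix \ref{app:b} we prove:

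\begin{lemma}\label{lem:adia}
As $R\to\infty$, the eigenvalues of $R\,D_{\bA^R}$ converge on bounded intervals, with multiplicities, to those of $d_\bA$. The convergence is uniform for compact families of paths.
\end{lemma}

For large $R$, let $\varrho_R(\bA)$ be $\varrho(\bA^R)$ with the eigenvalues corresponding to $\ker d_\bA$ omitted. For a constant path these eigenvalues vanish, since the Mayer--Vietoris sequence identifies $\ker D_{\bA^R}$ with $\ell\cap\ell'$. In that case $\varrho_R(\bA)$ is the rho invariant of a flat connection.

\begin{proposition}\label{prop:beta}
The number
\[\beta(w,w')=\eps(\bA)\ \exp\Big(2\pi ih^\vee S(\bA)-\frac{\pi i}4\varrho_R(\bA)\Big)\]
is independent of the path $\bA$ and of $R\gg0$.
\end{proposition}
\begin{proof}
Independence of $R$ follows from \ref{ss:rho}(a) and Lemma \ref{lem:adia}. For the same reasons, along a homotopy of paths, $\varrho_R-8h^\vee S$ changes by twice the spectral flow of $d_\bA$. This spectral flow equals $\pm\Mas$, with a fixed sign \cite{CLM1}.

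To find the sign, take a loop of paths sweeping out a sphere with $\int\omega\ne0$. Such a sphere exists by \ref{ss:moduli}(b). Then $\varrho_R$ returns to its initial value, $S$ changes by $\int\omega$, and $\Mas=2\int c_1=4h^\vee\int\omega$. So the sign is minus. Hence, along any homotopy, the exponential is multiplied by $\exp(\frac{\pi i}2\Mas)$, while $\eps$ is multiplied by its inverse.
\end{proof}

Constant paths and \ref{ss:rho}(b) give $\beta(w,w)=1$. For $J=J_{\gamma,c}$ we have $\beta(Jw,Jw')=\beta(w,w')$, because $J$ preserves the atlas and acts on paths by a $G'$-gauge transformation.

\subsection{The trivial bundle}
\begin{lemma}\label{lem:triv}
$\beta(v',U_Mv)=1$.
\end{lemma}
\begin{proof}
Use the constant path at a point $m\in\{e\}\times\D$. There $S=0$ and $\varrho=0$, so we have to show that $\eps=1$. For the pair $(v',v)$, the Lagrangians meet cleanly, and only along $\{e\}\times\D$. Since $\langle v_0',v_0\rangle>0$, stationary phase in Proposition \ref{prop:inner} gives $\eps=1$ for this pair.

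All the $\gamma_j$ have trivial holonomy at $m$. By the proof of Proposition \ref{prop:dehn}, $\theta_{\gamma_j}$ acts on the fiber of $\M$ over $m$ by continuation along a linearized Hamiltonian flow. We may therefore compute in the Schr\"odinger representation of the summand $H^1(\Sigma_0,\g)\subset T_mX^\circ$. On its complement the flows are trivial and the two Lagrangians agree. The twist becomes $\exp(i|\hat\zeta_j|^2/2\hbar)$, where $\hat\zeta_j$ quantizes the $\g$-valued linear function $\int_{\gamma_j}$.

Let $u',u$ be the distributions for the two transverse Lagrangian subspaces, so that $\langle u',u\rangle>0$. Split each $[\gamma_j]$ into a class bounding in the upper handlebody and one bounding in the lower handlebody. The Weyl relations, with the bracket of Proposition \ref{prop:skein}(c), then give for $\lambda_j\in\g$
\[\Big\langle u',\prod_je^{i\lambda_j\cdot\hat\zeta_j/\hbar}\,u\Big\rangle=\langle u',u\rangle\exp\Big(\frac i{2\hbar}\sum_{j,l}\on{lk}(\gamma_j,\gamma_l)\,\lambda_j\cdot\lambda_l\Big),\]
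where self-linking refers to the surface framing. Up to a positive factor,
\[e^{ie_j|\hat\zeta_j|^2/2\hbar}=e^{\pi ie_j\dim G/4}\int_\g e^{-ie_j|\lambda|^2/2\hbar}\,e^{i\lambda\cdot\hat\zeta_j/\hbar}\,d\lambda .\]
The inner product thus becomes a Fresnel integral for the form $Q$ on $\g^r$, whose null directions do not affect $\eps$. So the product of the twists has pairing $\exp\big(\frac{\pi i}4\dim G\,(\sum e_j+\sign Q)\big)$. This is cancelled by the leading term of the power of $\Delta$ in $U_M$.
\end{proof}

\subsection{Nontrivial bundles}
\begin{lemma}\label{lem:rot}
If $Y_{w_2}$ equals $Y_{w_1}$ or $Y_{w_3}$, then $\beta(w_1,w_3)=\beta(w_1,w_2)\,\beta(w_2,w_3)$.
\end{lemma}
\begin{proof}
Choose paths for $(w_1,w_2)$ and $(w_2,w_3)$ that are equal to one and the same connection in $L_{w_2}$ for $s\ge1/3$, respectively for $s\le2/3$. Exchanging their second halves gives paths for $(w_1,w_3)$ and $(w_2,w_2)$. This does not change the sum of the actions. By hypothesis it does not change the union of the two Riemannian manifolds either, so the sum of the terms $\eta_0$ is the same.

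Over the middle thirds of the necks, regard the two signature operators as one operator with coefficients in $\g\oplus\g$. Add to the connection a 1-form $t\,b(s)\,ds$ times the generator of rotations of the two summands, where $s=r/R$ and $b$ is a bump function of integral $1$. At $t=\pi/2$, the resulting operator is conjugate to the sum of the operators for the exchanged paths. The continuous variation of its eta invariant is the integral of a local density. This density vanishes, since the added term is locally a gauge transformation and the generator is traceless. Lemma \ref{lem:adia} applies to this family, with the same term added to $\nabla$. So the sum of the two invariants $\varrho_R$ changes by $-2\Mas$. Here $\Mas$ is the index of the rotating plane $\ell_1\oplus\ell_2$ relative to $\ell_2\oplus\ell_3$, all planes being transported to the midpoint.

In a chart, this rotation is quantized by the rotation of $\R^n\times\R^n$. The distributions $u_j$ of linear Lagrangians are even, so at $t=\pi/2$ it takes $u_1\otimes u_2$ to $u_2\otimes u_1$. Therefore $\eps_{22}\,\eps_{13}=\exp(-\frac{\pi i}2\Mas)\,\eps_{12}\,\eps_{23}$. The two changes cancel.
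\end{proof}

\begin{proposition}\label{prop:phase}
Let $w=J_cU_Mv$. A point of $L_{v'}\cap L_w$ determines a flat $G'$-connection $A$ on $M$, and at this point
\[\eps\,e^{2\pi i\kappa S}=e^{2\pi ik\cs(A)}\,e^{\pi i\varrho(A)/4}.\]
\end{proposition}
\begin{proof}
Let $J=J_{\gamma,c}$. The states $w_j$ and $Jw_j$ have the same underlying handlebody, and $\beta(w_1,Jw_2)=\beta(J^{-1}w_1,w_2)$. Applying Lemma \ref{lem:rot} to both sides gives
\[\frac{\beta(w_1,Jw_2)}{\beta(w_1,w_2)}=\beta(w_2,Jw_2)=\beta(J^{-1}w_1,w_1).\]
So this ratio depends on neither $w_1$ nor $w_2$. Choose $w_2$, using twists only, so that $\gamma$ bounds a disc in $Y_{w_2}$. Then $Jw_2=w_2$ as vectors. For a constant path, this means that $\eps e^{2\pi i\kappa S}=1$ at all large admissible levels, and hence $\eps e^{2\pi ih^\vee S}=1$. Since also $\varrho=0$, the ratio is $1$. Lemma \ref{lem:triv} now gives $\beta(v',w)=1$.

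A point of $L_{v'}\cap L_w$ is a flat connection on the connected sum of $M$ with $g_1$ copies of $S^1\times S^2$. Its Chern--Simons and rho invariants are those of its restriction $A$ to $M$. The claim follows from $\beta(v',w)=1$ and $\kappa=k+h^\vee$.
\end{proof}

\section{Quantum invariants at large level}
\subsection{Witten's formula}
We can now assemble the result.

\begin{theorem}\label{th:main}
Let $G'=G/Z$ be a compact, connected, simple Lie group, and let $M$ be a closed, connected, oriented 3-manifold. As $k\to\infty$ through the admissible levels,
\[\RT_k(M,G')=\sum_Ce^{2\pi ik\cs(C)}\,I_C(k)+O(k^{-\infty}),\]
where $C$ runs through the components of $\Hom(\pi_1M,G')$. With $d_C=\frac12\max_C(h^1-h^0)$, the contributions have the following properties.
\begin{enumerate}
\item If $C$ is nondegenerate, there is an asymptotic expansion
\[I_C(k)\sim k^{d_C}\ e^{\pi i\varrho(C)/4}\ \frac{\int_C\sqrt\tau}{\vol G'}\ \Big(1+\frac{a_1}k+\frac{a_2}{k^2}+\cdots\Big).\]
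\item In general $I_C(k)=O(k^{d_C})$, and for some positive integers $l,l'$ there is an asymptotic expansion
\[I_C(k)\sim k^{d_C}\sum_{j=0}^\infty\sum_{j'=0}^{l'}a_{jj'}\,k^{-j/l}(\log k)^{j'} .\]
\end{enumerate}
\end{theorem}
\begin{proof}
By \eqref{eq:heegaard}, \eqref{eq:factor} and Proposition \ref{prop:inner}, the invariant is $(\#Z\ S_{00})^{1-g_0}$ times a finite sum of integrals \eqref{eq:osc}, modulo $O(k^{-\infty})$. The critical points for a given $c$ are the points of $L_{U_Mv}\cong G^{g_0}\times\D$ at which the $g_0$ relators take the corresponding values in $Z$. Taken over all $c$, they form the sets $\tilde C\times\D$, where $\tilde C\subset G^{g_0}$ is the preimage of $C\subset(G')^{g_0}$. With small supports, each integral involves just one component $C$, and we group the integrals accordingly.

The Hessian $S''$ is the symplectic pairing between the tangent planes of the two Lagrangians. By \eqref{eq:pair}, it vanishes in the directions of $\D$, and on $\g^{g_0}$ it is the map $\partial$ of \eqref{eq:fox}, up to sign. Its rank is therefore
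\[r_A=(g_0-1)\dim G-(h^1-h^0).\]
Stationary phase in $r_A$ of the variables bounds the integral by $O(\kappa^{-r_A/2})$. Together with \eqref{eq:s00}, this gives $I_C=O(k^{d_C})$.

Now consider an oscillatory integral with real analytic phase, and with smooth amplitude supported close to a critical point. After dividing by the exponential of the critical value, it has an asymptotic expansion in terms $\kappa^\alpha(\log\kappa)^j$ with $j<n$. The exponents $\alpha$ lie in finitely many decreasing arithmetic progressions of rational numbers, which depend only on the phase \cite[Theorem 6.3]{AGV}. Applying this to each coefficient of $b$, and re-expanding in $k=\kappa-h^\vee$, we obtain (b).

If $C$ is nondegenerate, then $S$ is a Morse--Bott function along $\tilde C\times\D$. The kernel of the signature operator on the connected sum has constant dimension there, so $\varrho$ is constant on $C$. By stationary phase and Proposition \ref{prop:phase}, the integrals belonging to $C$ add up to a classical series with leading term $1$, times
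\[e^{2\pi ik\cs(C)}\,e^{\pi i\varrho(C)/4}\ \kappa^{-r_A/2}\,(\vol G)^{-g_0}\int_{\tilde C}\sqrt\tau .\]
Indeed, the density $\sqrt{\mu_w\mu_{w'}}\,|\det S''|^{-1/2}$, with the determinant taken in the normal directions, is by \eqref{eq:fox} the product of $(\vol G)^{-g_0}\sqrt\tau$ with the density on $\D$. The integral over $\D$ cancels the denominator $\int\chi^2\mu$. Finally, $\tilde C\to C$ has degree $\#Z^{g_0}$, and $\vol G=\#Z\,\vol G'$. Multiplying by $(\#Z\ S_{00})^{1-g_0}$ gives (a).
\end{proof}

\subsection{The case $G'=\on{SO}(3)$, $M=\R P^3$}
This example checks the constants on a nontrivial bundle. Here $k_Z=4$ and $\kappa=k+2$. Surgery on the 2-framed unknot gives, for the nonzero class $z$,
\[\RT_k(M;z)=\frac2{\Delta\kappa}\sum_{j=1}^{\kappa-1}(-1)^{j-1}\sin^2\!\Big(\frac{\pi j}\kappa\Big)\,e^{\pi i(j^2-1)/\kappa}.\]
By Poisson summation, the leading term comes from $j=\kappa/2$, and equals $2(-1)^{k/4}k^{-1/2}$.

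On the other side, $C$ is the conjugacy class of rotations by $\pi$. We have $h^1-h^0=-1$, and $\cs=\frac18$ modulo $\frac14\Z$. Since $M$ has an orientation reversing diffeomorphism, $\varrho=0$. The map $\partial$ has eigenvalues $2,0,0$, so $\sqrt\tau$ is $2^{-1/2}$ times the area form. As $\on{area}(C)/\vol G'=2\sqrt2$, Theorem \ref{th:main}(a) gives $2(-1)^{k/4}k^{-1/2}$ as well.

\appendix
\section{Almost commuting operators}\label{app:a}
\subsection{Proof of Proposition \ref{prop:calc}}
We use only that elements of $\A$ are bounded, that commutators lie in $\hbar\A$, and that the $x_j$ generate modulo $\hbar$. We may assume that all functions have compact support.

Put $e_s=e^{is\cdot x}$. Since $e_s$ is unitary, Taylor's formula gives
\begin{equation}\label{eq:taylor}
e_s\,a\,e_{-s}=\sum_{j<l}\frac1{j!}\on{ad}_{is\cdot x}^j(a)+O(\hbar^l|s|^l),
\end{equation}
and the $j$-th term is a polynomial in $s$ with coefficients in $\hbar^j\A$. Insert this into
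\[-i\partial_{s_j}e_s=\Big(\int_0^1e_{ts}\,x_j\,e_{-ts}\,dt\Big)e_s,\]
and integrate against $\hat f$. The result is an expansion
\begin{equation}\label{eq:left}
x_jf(x)\sim(\xi_jf)(x)+\sum_{|\alpha|>0}\hbar^{|\alpha|}a_{j\alpha}\,(\partial^\alpha f)(x),\qquad a_{j\alpha}\in\A .
\end{equation}

We claim that $af(x)\sim(\mathsf D^af)(x)$ for every $a\in\A$. Here $\mathsf D^a$ is a power series in $\hbar$ of differential operators with polynomial coefficients, starting with multiplication by a polynomial that represents $a$ modulo $\hbar$. Suppose this is known modulo $\hbar^l$ for all $a$. By \eqref{eq:left}, it then holds modulo $\hbar^{l+1}$ for the $x_j$, and so for polynomials in the $x_j$. Every $a$ differs from such a polynomial by an element of $\hbar\A$, which completes the induction.

For (a), the formal series $f_s=\exp(is\cdot\mathsf D^y)f'$ has coefficients of the form $e^{is\cdot\mathsf y(\xi)}$ times differential operators applied to $f'$, polynomial in $s$ and $\xi$. As $\mathsf y$ is real, their derivatives grow polynomially in $s$. The truncations of $f_{ts}(x)$ solve the equation $\partial_tF=i(s\cdot y)F$ up to $O(\hbar^l)$, with a constant polynomial in $s$. Since $s\cdot y$ is self-adjoint, Duhamel's formula gives $e^{is\cdot y}f'(x)\sim f_s(x)$, with errors of the same kind. Now integrate against $\hat f$.

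For (b), apply \eqref{eq:taylor} to $[H,e_s]=(H-e_sHe_{-s})e_s$. Integrating against $\hat f$ and using the claim, we find
\[\frac i\hbar[H,f(x)]\sim(\mathsf Df)(x).\]
Here $\mathsf D$ is a series of differential operators starting with a real vector field, whose $j$-th component represents $\frac i\hbar[H,x_j]$ modulo $\hbar$. Cut off the coefficients of $\mathsf D$ outside a large ball; this does not change $(\mathsf Df)(x)$. The equation $\partial_tf_t=\mathsf Df_t$ is then solved order by order, by integrating along the flow $\varphi_t$ of the vector field. Duhamel's formula gives $e^{itH/\hbar}f(x)e^{-itH/\hbar}\sim f_t(x)$. Every estimate used involves finitely many derivatives of $f$ and $f'$. \qed

\subsection{Intertwiners}
\begin{lemma}\label{lem:schur}
Let $K$ be a tempered operator on $L^2(\R^n)$, with $F_jK\equiv KF_j'$ on $B$. Suppose that the pseudodifferential operators $F_j$ and $F_j'$ have the same real principal symbols, and that these embed $B$ in $\R^N$. Then near any $z_0\in B$, the Weyl symbol of $K$ is a tempered scalar times a classical symbol equal to $1$ at $z_0$, modulo $O(\hbar^\infty)$.
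\end{lemma}
\begin{proof}
Cut off $K$ on both sides, and let $u(z)$ be its Weyl symbol. Regard $u$ as a semiclassical distribution on $\R^{2n}$. Left multiplication by $F_j$ and right multiplication by $F_j'$ act on it as pseudodifferential operators. The differences of their principal symbols cut out the zero section of $T^*\R^{2n}$ transversally. Hence, over a neighborhood of $z_0$, the microsupport of $u$ lies in the zero section, and we can combine the equations into
\[(\hbar\partial_l-\hbar R_l)u\equiv0,\qquad l=1,\ldots,2n,\]
with $R_l$ pseudodifferential. By Taylor's formula in the fibers, every pseudodifferential operator is microlocally the sum of a function of $z$, a left combination of the $\hbar\partial_l-\hbar R_l$, and $\hbar$ times another such operator. Iterating this for the $R_l$ gives $\partial_lu\equiv r_l(z;\hbar)u$, with classical functions $r_l$. Integration along rays from $z_0$ yields $u\equiv u(z_0)\exp\int\sum r_l\,dz_l$.
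\end{proof}

\section{The adiabatic limit}\label{app:b}
We prove Lemma \ref{lem:adia}; compare \cite{Yo,CLM2}. On the neck,
\[D=\mathsf I\big(\partial_r+\mathsf B(r/R)\big),\]
where $\mathsf I$ is a constant complex structure, and $\mathsf B(s)$ is self-adjoint, elliptic, and anticommutes with $\mathsf I$. Since $A_s$ is irreducible, $\ker\mathsf B(s)$ consists of the harmonic 1-forms, and has constant dimension. Let $\Pi(s)$ be the projection onto it.

Attach a half-infinite cylinder to $Y_w$. By \cite{APS}, the bounded solutions of $D\phi=0$ converge exponentially along the cylinder, and their limits form the image $\ell$ of $H^1(Y_w,\g)\to H^1(\Sigma,\g)$. The solutions with limit zero correspond to the kernel of this restriction map, which vanishes for a handlebody. So the bounded solutions are in bijection with $\ell$. The same holds at the other end.

Suppose $d_\bA u=\lambda u$. On the neck put
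\[\phi=u-R^{-1}\mathsf B^{-1}(1-\Pi)\partial_su,\qquad s=r/R .\]
The second term vanishes near the ends. Extend $\phi$ over the handlebodies by the bounded solutions with limits $u(0)$ and $u(1)$, adding their exponentially decaying tails, with a cutoff, on the neck. Then $\|\phi\|^2\sim R\|u\|^2$ and $\|(D-\lambda/R)\phi\|=O(R^{-1})$. Hence $RD$ has at least as many eigenvalues near $\lambda$ as $d_\bA$ has.

Conversely, take a sequence $R\to\infty$ and solutions of $RD\phi_R=\lambda_R\phi_R$, with $\lambda_R\to\lambda$. Normalize so that the largest $L^2$-norm on a handlebody, or on a piece of the neck of length one, equals $1$. By elliptic estimates, translates subconverge to bounded solutions on a full cylinder or on a handlebody with cylindrical end. Those on a full cylinder are constant and lie in $\ker\mathsf B$. So $(1-\Pi)\phi_R\to0$ uniformly on compact subsets of $0<s<1$. The component $u_R=\Pi\phi_R$ satisfies
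\[\nabla_su_R=-\lambda_R\mathsf Iu_R+\Pi(\partial_s\Pi)(1-\Pi)\phi_R,\]
and $\partial_s\Pi=0$ near the ends. Thus $u_R$ subconverges uniformly to a solution of $\mathsf I\nabla_su=\lambda u$. Its boundary values are limits of bounded solutions on the handlebodies, so they lie in $\ell$ and $\ell'$. If $u$ were zero, all the local limits would vanish, contradicting the normalization. Finally, $R^{-1}\langle\phi_R,\phi_R'\rangle\to\langle u,u'\rangle$ for two such sequences. Orthogonal eigenfunctions therefore have nonzero orthogonal limits, which gives the upper bound on multiplicities.

Both arguments allow the path to vary in a convergent sequence, which gives uniformity. They also apply to the pair of manifolds in Lemma \ref{lem:rot}, since the term added to $\partial_s$ there commutes with $\mathsf I$ and $\mathsf B$. \qed

\end{document}
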